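\documentclass[oneside, a4paper, 11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\theoremstyle{definition}
\newtheorem{example}[subsubsection]{Example}

\numberwithin{equation}{section}

\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mE}{\mathbb{E}}
\newcommand{\mF}{\mathbb{F}}
\newcommand{\bk}{\Bbbk}
\newcommand{\TSpec}{\operatorname{TSpec}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\TAnn}{\operatorname{TAnn}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Tilt}{\operatorname{Tilt}}
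\newcommand{\gr}{\operatorname{gr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\aaa}{\mathtt{a}}
\newcommand{\bbb}{\mathtt{b}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\Ver}{\mathtt{Ver}}
\newcommand{\unit}{\mathbf{1}}

\begin{document}

\title[Prime ideals of the infinite symmetric group algebra]{The prime ideals of the infinite symmetric group algebra in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify all prime ideals in the group algebra of the finitary symmetric group over a field of characteristic $p>0$. The non-zero ones are labelled by a non-zero object of the higher Verlinde category $\Ver_{p^\infty}$, taken over an extension field, together with a $p$-regular partition. We also prove Coulembier's conjecture that the semiring of T-prime ideals is the split Grothendieck semiring of $\Ver_{p^\infty}$.
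\end{abstract}

\maketitle

\section*{Introduction}

Let $\bk$ be a field and let $S_\infty$ be the group of finitely supported permutations of the positive integers. In characteristic zero, the prime ideals of $\bk S_\infty$ have been known since the 1970s, see \cite{Br, FL}. In characteristic $p>0$, the study of the ideals was promoted by Zalesskii \cite{Za1, Za2}. The maximal ideals were classified by Baranov and Kleshchev \cite{BK} for $p>2$, and recently by Coulembier \cite{Co5} for $p=2$. The main tool in this area, the theory of inductive systems, only detects semiprimitive ideals, and by \cite[Remark~2.4.7]{Co4} there are prime ideals that are not semiprimitive. In this paper we determine the whole set of prime ideals.

Our point of departure is the link with symmetric tensor categories from \cite{Co3, Co4}. The braiding on the powers of an object $X$ in such a category defines an ideal $\TAnn(X)$ in $\bk S_\infty$. For $\bk$ algebraically closed, Coulembier isolated in \cite{Co4} the semiring $\TSpec\bk S_\infty$ of \emph{T-prime} ideals, to which these ideals belong. He conjectured that $\TAnn$ identifies it with the split Grothendieck semiring of the higher Verlinde category $\Ver_{p^\infty}$ of \cite{BE, BEO, Co2}. Injectivity on $\Ver_p$ and $\Ver_4$ was verified in \cite{Co4}, and further cases, at the level of inductive systems, in \cite{Co5}.

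Assume from now on that $\mathrm{char}(\bk)=p>0$. Let $K\supset\bk$ be an algebraically closed field, $X$ a non-zero object in $\Ver_{p^\infty}(K)$ and $\lambda$ a $p$-regular partition of $r\ge0$, with simple $S_r$-module $D^\lambda$. We let $I(X,\lambda)$ be the set of elements of $\bk S_\infty$ that act as zero on
\[\Ind^{S_d}_{S_r\times S_{d-r}}\left(D^\lambda\boxtimes X^{\otimes(d-r)}\right)\]
for all large $d$. Thus $I(X,\varnothing)=\TAnn(X)$. For objects $X_1,X_2$ over $K_1,K_2$, we write $X_1\sim X_2$ if they become isomorphic after extending scalars along some $\bk$-embeddings of $K_1$ and $K_2$ into one algebraically closed field.

\begin{thmA}
The non-zero prime ideals in $\bk S_\infty$ are precisely the ideals $I(X,\lambda)$. We have $I(X,\lambda)=I(Y,\mu)$ if and only if $X\sim Y$ and $\lambda=\mu$.
\end{thmA}

In characteristic zero the same formula, with $X$ a super vector space, produces the non-zero prime ideals, compare \cite[Theorems~3.1.3 and~4.2.3]{Co4}. This suggested the shape of Theorem~A. The new feature is that $X$ need not be semisimple and can vary in continuous families. A non-semisimple $X$ gives prime ideals that are not semiprimitive, and a generic member of a family gives a weakly T-prime ideal that is not T-prime. No ideal of the latter kind was known in \cite{Co4}.

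\begin{thmB}
Let $\bk$ be algebraically closed and $\cC$ a tensor category of moderate growth over $\bk$. The semiring homomorphism
\[\TAnn_{\cC}:\;M^{\oplus}(\cC)\;\to\;\TSpec\bk S_\infty\]
is an isomorphism if and only if $\cC\simeq\Ver_{p^\infty}$.
\end{thmB}

This is the isomorphism statement in \cite[Conjecture~5.1.2]{Co4}. We do not treat the other assertions of that conjecture, which concern inductive systems and the injectivity of $\TAnn_{\cC}$ for other $\cC$. Nor do we determine the inclusions between the ideals in Theorem~A.

We rely on two recent theorems. Every \emph{finite} tensor category fibres over $\Ver_{p^\infty}$, by \cite{CF, OA}, and such fibre functors are unique, by \cite{CFNO}. The categories attached to prime ideals are not given as abelian categories, and their abelian envelopes are typically not finite. We therefore first construct the envelopes, and then map them to finite categories by means of a derived Frobenius twist. This handles the weakly T-prime ideals. A general prime ideal has a `radical' that is weakly T-prime, so of the form $\TAnn(X)$. We realise the prime ideal as the annihilator of a module over the tensor algebra of $X$, and extract $\lambda$ from that module.

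The paper is organised as follows. Section~\ref{SecPrel} fixes notation and states the results that we quote. In Section~\ref{SecInt} we attach a tensor category to a weakly T-prime ideal, and in Section~\ref{SecFib} we construct its fibre functor. Section~\ref{SecT} contains the classification of (weakly) T-prime ideals and the proof of Theorem~B. In Section~\ref{SecMod} we study the ideals $I(X,\lambda)$, and in Section~\ref{SecClass} we prove that there are no other non-zero prime ideals.

\section{Preliminaries}\label{SecPrel}

Throughout, $\bk$ is a field of characteristic $p>0$. We write $[d]=\{1,\ldots,d\}$.

\subsection{Symmetric groups}

\subsubsection{} Ideals are two-sided unless stated otherwise. We write $(f)$ for the ideal generated by $f$, and $I_d=I\cap\bk S_d$ for an ideal $I<\bk S_\infty$. For $f\in\bk S_d$ and $g\in\bk S_e$, let $f\bullet g\in\bk S_{d+e}$ be the image of $f\otimes g$, and let $1_d$ be the identity of $\bk S_d$. Increasing $d$, or exchanging $f$ and $g$, replaces $f\bullet g$ by a conjugate. So neither affects whether $f\bullet g$ lies in a given ideal.

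Following \cite[Definition~2.1.3]{Co4}, an ideal $P$ is {\bf weakly T-prime} if $f\bullet g\in P$ implies $f\in P$ or $g\in P$. It is {\bf T-prime} if all maps
\[\bk S_d/P_d\otimes\bk S_e/P_e\;\to\;\bk S_{d+e}/P_{d+e}\]
are injective. The set $\TSpec\bk S_\infty$ consists of the non-zero T-prime ideals, including $\bk S_\infty$.

\subsubsection{}\label{skew} Set $a_n=\sum_{\sigma\in S_n}\mathrm{sgn}(\sigma)\sigma$. Every non-zero ideal in $\bk S_\infty$ contains some $a_n$, see \cite[Lemma~4.10 and Proposition~A.1]{CEO1} or \cite[\S5.2.1]{Co4}. The simple modules $D^\lambda$ are defined over $\mF_p$ and absolutely simple. We use the same symbol over every field.

\subsection{Monoidal categories}

\subsubsection{} An {\bf SM category} is an essentially small $\bk$-linear symmetric monoidal category, and an {\bf SM functor} is a $\bk$-linear symmetric monoidal functor. We call an SM category {\bf integral} if $\unit\neq0$ and the tensor product of two non-zero morphisms is non-zero. It is {\bf faithfully integral} if moreover all maps
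\[\Hom(Y,Z)\otimes_{\bk}\Hom(Y',Z')\;\to\;\Hom(Y\otimes Y',Z\otimes Z')\]
are injective.

A {\bf tensor category} over a field $K\supset\bk$ is a $K$-linear rigid abelian SM category, with objects of finite length and $\End(\unit)=K$. It is faithfully integral over $K$, see \cite[\S2.1]{CEO3}. A {\bf tensor functor} is an exact $K$-linear SM functor between tensor categories over $K$. For an object $X$ in a tensor category, $\TAnn(X)_d$ is the kernel of $\bk S_d\to\End(X^{\otimes d})$. The ideal $\TAnn(X)$ is weakly T-prime, and it is non-zero if the category has moderate growth, see \cite[\S2.4]{Co4}.

For an object $Y$ in an SM category, $\aaa(Y)$ is the supremum of all $n$ for which $a_n$ is non-zero on $Y^{\otimes n}$.

\begin{lemma}\label{LemFilt}
Consider an abelian SM category with exact tensor product, in which tensor products of non-zero objects are non-zero. If $Y$ has a filtration with subquotients $Y_1,\ldots,Y_s$, then $\aaa(Y)\ge\sum_i\aaa(Y_i)$.
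\end{lemma}
\begin{proof}
Taking images shows that tensor products of non-zero morphisms are non-zero. Take $m_i\le\aaa(Y_i)$ and $m=\sum_im_i$. The associated graded of $a_m$ on $Y^{\otimes m}$ is $a_m$ on $(\oplus_iY_i)^{\otimes m}$. Its matrix entry on $\otimes_iY_i^{\otimes m_i}$ is $\otimes_ia_{m_i}\neq0$.
\end{proof}

We will twice use the following form of Cramer's rule.

\begin{lemma}\label{LemCramer}
Let $f:Y\to Z$ and $\phi:Y'\to Z$ be morphisms in an SM category, with $a_{s+1}\circ(f^{\otimes s}\otimes\phi)=0$. There is $\gamma:Y^{\otimes s}\otimes Z\to Z^{\otimes s}\otimes Y$ with
\[(a_s\circ f^{\otimes s})\otimes\phi\;=\;(Z^{\otimes s}\otimes f)\circ\gamma\circ(Y^{\otimes s}\otimes\phi).\]
\end{lemma}
\begin{proof}
The left-hand side is the sum of $-\mathrm{sgn}(\sigma)\,\sigma\circ(f^{\otimes s}\otimes\phi)$ over all $\sigma\in S_{s+1}\setminus S_s$. In each term the last output comes from one of the copies of $f$, so each term has the required form.
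\end{proof}

\subsection{Higher Verlinde categories}

\subsubsection{} Let $K$ be algebraically closed. The finite tensor category $\Ver_{p^m}(K)$ is the abelian envelope of the quotient of $\Tilt SL_2$ by the tensor ideal generated by the $m$-th Steinberg module. It is incompressible: every tensor functor out of it is an equivalence onto a tensor subcategory. These categories form a chain with union $\Ver_{p^\infty}(K)$, see \cite{BEO, Co2}.

As a linear category, $\Ver_{p^m}(K)$ is the module category of a finite dimensional algebra defined over $\mF_p$. An embedding $K\to\Omega$ gives an exact SM functor $X\mapsto X_\Omega$ to $\Ver_{p^m}(\Omega)$. It does not change $\TAnn(X)$ or $I(X,\lambda)$.

\begin{theorem}\label{ThmQuoted} Let $K$ be algebraically closed of characteristic $p$.
\begin{enumerate}
\item \emph{(\cite{CF, OA})} Every finite tensor category over $K$ admits a tensor functor to $\Ver_{p^m}(K)$ for some $m$.
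\item \emph{(\cite[Proposition~4.2]{CFNO}, based on \cite{CEO2, Co6})} For $1\le m\le\infty$, any two tensor functors from a tensor category over $K$ to $\Ver_{p^m}(K)$ are isomorphic.
\end{enumerate}
\end{theorem}

\section{Integral monoidal categories}\label{SecInt}

\subsection{Tilting modules}

Links between exterior powers, tilting modules and ideals in $\bk S_\infty$, close to the one below, appear in \cite{BEEO, Co5, CFNO}.

\subsubsection{} Fix $n>0$ and let $V$ be the natural representation of $G=GL_n$ over $\bk$. Let $\cE\subset\Rep G$ be the full subcategory of the modules $\Lambda^\alpha=\otimes_i\Lambda^{\alpha_i}V$, with $0\le\alpha_i\le n$. The category $\Tilt G$ of tilting modules is obtained from $\cE$ by inverting $\det=\Lambda^nV$ and taking direct sums and summands.

With $d=\sum_i\alpha_i$, the element $a_\alpha=a_{\alpha_1}\bullet a_{\alpha_2}\bullet\cdots$ acts on $V^{\otimes d}$ as the composite of a surjection $\pi_\alpha:V^{\otimes d}\to\Lambda^\alpha$ and an injection $\iota_\alpha:\Lambda^\alpha\to V^{\otimes d}$. By \cite{DP}, the algebra $B_d=\End_G(V^{\otimes d})$ is the quotient of $\bk S_d$ by $(a_{n+1})_d$.

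For $f:\Lambda^\alpha\to\Lambda^\beta$ of degree $d$, there are $x_f,y_f\in B_d$ with
\[f\pi_\alpha=\pi_\beta x_f\qquad\mbox{and}\qquad\iota_\beta f=y_f\iota_\alpha.\]
If $n\ge d$, this holds since $V^{\otimes d}$ is a projective and injective polynomial representation. In general, we lift $f$ to $GL_N$ for large $N$. This is possible since truncation from $GL_N$ to $GL_n$ is surjective on morphisms between polynomial tilting modules, see \cite[\S4.2 and Appendix]{Do}. Setting $z_f=\iota_\beta f\pi_\alpha\in B_d$, we find
\begin{equation}\label{EqZ}
z_f=a_\beta x_f=y_fa_\alpha,\qquad z_{g\circ f}=y_gz_f=z_gx_f,\qquad z_{f\otimes g}=z_f\bullet z_g.
\end{equation}

\begin{prop}\label{PropTilt}
\begin{enumerate}
\item Let $P$ be a weakly T-prime ideal with $a_n\notin P$ and $a_{n+1}\in P$. There is a tensor ideal $\cJ_P$ in $\Tilt G$ that contains a morphism $f$ of $\cE$ if and only if $z_f$ is in the image of $P$. The quotient $\cA_P=\Tilt G/\cJ_P$ is integral, and faithfully integral if $P$ is T-prime.
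\item Let $X$ be an object in a tensor category $\cD$ with $\aaa(X)=n$. There is an SM functor $\Phi_X:\Tilt G\to\cD$ that sends $\Lambda^iV$ to $\Lambda^iX:=\im(a_i)\subset X^{\otimes i}$. Its kernel is $\cJ_P$ for $P=\TAnn(X)$.
\end{enumerate}
\end{prop}
\begin{proof}
For part (1), equation~\eqref{EqZ} shows that the condition defines a tensor ideal in $\cE$. The morphism spaces of the quotient embed in the algebras $\bk S_d/P_d$, in a way that turns $\otimes$ into $\bullet$. So the quotient is integral, and faithfully integral if $P$ is T-prime. The identity of $\det$ is not in the ideal, since $a_n\notin P$. Hence $f$ is in the ideal if and only if $f\otimes\det$ is. The ideal therefore extends uniquely to $\Tilt G$, and both properties of the quotient persist.

For part (2), note that $B_d$ acts on $X^{\otimes d}$. By \eqref{EqZ}, the element $z_f$ kills the kernel of $a_\alpha$ and takes values in the image of $a_\beta$. So it induces a morphism $\im(a_\alpha)\to\im(a_\beta)$, which is zero if and only if $z_f$ is in the image of $\TAnn(X)$. Again by \eqref{EqZ}, this defines an SM functor $\cE\to\cD$.

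The image $L$ of $\det$ is non-zero and its self-braiding is the identity. Taking mates, we see that the braiding $L^\ast\otimes L\to L\otimes L^\ast$ factors through $\unit$. Hence $L$ is invertible, and the functor extends to $\Tilt G$.
\end{proof}

\subsubsection{}\label{pairing} We record two consequences for $X$ as in part (2). First, $L=\Lambda^nX$ is invertible, with trivial self-braiding. Second, choose $c\in\bk S_n$ with $a_n=c\,(1_1\bullet a_{n-1})$. Then $c$ restricts to a morphism $X\otimes\Lambda^{n-1}X\to L$. It is the image of the product $V\otimes\Lambda^{n-1}V\to\det$, so it is a perfect pairing.

\subsection{Abelian envelopes}

In characteristic zero, a result of the following type is due to O'Sullivan \cite{OS}. See \cite{CEO3} for a discussion of the question in general, and \cite{Co2} for the construction of envelopes from presheaves.

\begin{theorem}\label{ThmEnv}
Let $\cA$ be an additive, rigid and integral SM category in which $\aaa$ is finite on all objects. There are a field $K\supset\bk$, a tensor category $\cA^{\ab}$ over $K$ in which $\aaa$ is finite on all objects, and a faithful SM functor $\cA\to\cA^{\ab}$, with the following properties.
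\begin{enumerate}
\item Every faithful SM functor $F$ from $\cA$ to a tensor category $\cD$, over any extension of $\bk$, extends to an exact SM functor $\cA^{\ab}\to\cD$. If $\cA$ is abelian, then $F$ is itself exact.
\item If $\cA$ is faithfully integral, then $K=\bk$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\mathcal U$ be the class of non-zero morphisms $u:U\to\unit$ in $\cA$. It is closed under tensor products. For $f:Y\to Z$ in $\cA$, let $s\ge0$ be maximal with $a_s\circ f^{\otimes s}\neq0$. We apply Lemma~\ref{LemCramer} with $\phi=f$ and take mates. This gives $u\in\mathcal U$ and $\gamma:U\otimes Z\to Y$ with
\begin{equation}\label{EqReg}
u\otimes f\;=\;f\circ\gamma\circ(U\otimes f).
\end{equation}

\emph{Construction.} Let $\cP$ be the category of linear presheaves on $\cA$, with Day convolution. Tensoring with an object of $\cA$ is exact, by rigidity. Call $M\in\cP$ \emph{torsion} if for each $\phi:Y\to M$ with $Y\in\cA$ there is $u\in\mathcal U$ with $u\otimes\phi=0$. The torsion presheaves form a localising subcategory, which is stable under tensoring with $\cA$. Resolving $N\in\cP$ by sums of representable presheaves shows that $M\otimes N$ and $\mathrm{Tor}_1(M,N)$ are torsion whenever $M$ is. So the Serre quotient $\cQ$ of $\cP$ inherits a symmetric tensor product that preserves colimits.

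Representable presheaves have no torsion, since $\cA$ is integral, so $\cA\to\cQ$ is faithful. The cokernel of any $u\in\mathcal U$ is torsion, since $u\otimes\phi=u\circ(U\otimes\phi)$ for $\phi:Y\to\unit$. Hence all $u\in\mathcal U$ are epimorphisms in $\cQ$, and $\unit$ is simple in $\cQ$.

\emph{The tensor product of $\cQ$ is exact.} Every object is a filtered colimit of cokernels $M$ of morphisms $f:Y\to Z$ in $\cA$, so it suffices to show that such $M$ is flat. By \eqref{EqReg}, the morphism $u\otimes Z-f\gamma$ induces $t:U\otimes M\to Z$, whose composite with $Z\to M$ is $u\otimes M$. For a monomorphism $N'\to N$, let $T$ be the kernel of $M\otimes N'\to M\otimes N$. Since $Z$ is flat, $t\otimes N'$ vanishes on $U\otimes T$. Hence so does $u\otimes M\otimes N'$. But $u\otimes T$ is an epimorphism, so $T=0$.

\emph{Finiteness.} If $M\neq0$ in $\cQ$, there is a non-zero morphism $Y\to M$ with $Y\in\cA$, and hence a monomorphism $\unit\to M\otimes Y^\ast$. So $M\otimes N\neq0$ for $N\neq0$. By Lemma~\ref{LemFilt}, each $Y\in\cA$ has length at most $\aaa(Y)$ in $\cQ$. Let $\cA^{\ab}$ be the category of objects of finite length in $\cQ$. These are the cokernels of morphisms in $\cQ$ between objects of $\cA$. As the tensor product is exact, the cokernel of such a morphism $g$ has the kernel of $g^\ast$ as a dual. So $\cA^{\ab}$ is a tensor category over the field $K=\End_{\cQ}(\unit)$, and $\aaa$ is finite on it.

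\emph{Part (1).} For $f$ as in \eqref{EqReg}, set $f'=u\otimes Y-\gamma\circ(U\otimes f)$, so that $ff'=0$. On $F(U)\otimes\ker F(f)$, the morphism $F(f')$ equals $F(u)\otimes\id$, and $F(u)\neq0$ is an epimorphism. Therefore
\begin{equation}\label{EqWeak}
\im F(f')\;=\;\ker F(f).
\end{equation}
If $\cA$ is abelian, this shows that $F$ is left exact, and then exact by duality.

In general, let $F_!:\cP\to\Ind\cD$ be the colimit preserving SM extension of $F$. By \eqref{EqWeak}, its first left derived functor vanishes on the cokernels of morphisms in $\cA$. It then vanishes on their filtered colimits, so $F_!$ is exact. It kills torsion presheaves, because each $F(u)$ is an epimorphism. So it descends to $\cQ$, and it sends $\cA^{\ab}$ into $\cD$.

\emph{Part (2).} For $\kappa\in K$ there are $u\in\mathcal U$ and $v$ in $\cA$ with $\kappa u=v$. Then $u\otimes v=v\otimes u$ in $\cQ$, and hence in $\cA$. If $\cA$ is faithfully integral, this forces $v\in\bk u$, so $\kappa\in\bk$.
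\end{proof}

\begin{corollary}\label{CorBase}
Let $\cC$ be a tensor category over $K$ in which $\aaa$ is finite on all objects.
\begin{enumerate}
\item For a field $\Omega\supset K$, there are a tensor category $\cC_\Omega$ over $\Omega$ and an exact $K$-linear SM functor $\cC\to\cC_\Omega$. Every exact $K$-linear SM functor from $\cC$ to a tensor category over $\Omega$ extends to a tensor functor on $\cC_\Omega$.
\item Let $R\neq0$ be a commutative algebra in $\Ind\cC$. There is an exact $K$-linear SM functor $\Theta$ from $\cC$ to a tensor category over an algebraically closed field, such that $\Theta(Y)\simeq\Theta(Z)$ whenever $Y\otimes R\simeq Z\otimes R$ as $R$-modules.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), let $\cA$ be obtained from $\cC$ by applying $-\otimes_K\Omega$ to the morphism spaces. It is faithfully integral over $\Omega$, and we put $\cC_\Omega=\cA^{\ab}$. An exact functor as in the statement extends to a faithful functor on $\cA$, because it preserves the monomorphisms $\Hom(\unit,Y)\otimes_K\unit\to Y$.

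For (2), we may replace $R$ by its quotient by a maximal ideal. Let $\cA$ be the category of free modules $Y\otimes R$ with $Y\in\cC$. Every non-zero morphism to $R$ in $\cA$ is an epimorphism of $R$-modules. By rigidity, $\cA$ is therefore integral. The functor $\cC\to\cA^{\ab}$ is faithful and hence exact. We compose it with an extension of scalars as in (1).
\end{proof}

\section{Fibre functors}\label{SecFib}

In this section $\bk$ is algebraically closed. We prove the following form of \cite[Conjecture~1.4]{BEO} by reducing it to Theorem~\ref{ThmQuoted}(1).

\subsection{Derived Frobenius twists}

\begin{theorem}\label{ThmFib}
Let $\cC$ be a tensor category over $\bk$, generated by an object $X$ with $\aaa(X)<\infty$. Then there is an exact SM functor $\cC\to\Ver_{p^m}(K)$, for some $m$ and some algebraically closed $K\supset\bk$.
\end{theorem}

\subsubsection{} We may assume that $n=\aaa(X)>0$, and we set $G=GL_n$. The natural functor $K^b(\Tilt G)\to D^b(\Rep G)$ is a symmetric monoidal equivalence. We represent $M\in\Rep G$ by a complex of tilting modules, apply $\Phi_X$ and take cohomology. This produces an object $H(M)$ in the tensor category of $\mZ/2$-graded objects of $\cC$, with the Koszul sign rule.

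By the K\"unneth formula $H$ is an SM functor, and $H(V)=X$. It sends a short exact sequence to a sequence that is exact in the middle. The subquotients of the objects $H(M)$ form a tensor category $\cD$ containing $\cC$. Since $H$ is an SM functor,
\begin{equation}\label{EqUpper}
\aaa(H(M))\;\le\;\dim M.
\end{equation}
For $Y\in\cD$, let $\bbb(Y)$ be the sum of the values of $\aaa$ on the composition factors of $Y$. Then $\bbb$ is additive on short exact sequences and positive on non-zero objects. By Lemma~\ref{LemFilt} we have $\bbb(Y)\le\aaa(Y)$.

\subsubsection{} The ring $K_0(\cC)$ is commutative, non-zero and torsion-free. So it has a homomorphism to an algebraically closed field $\mE$ of characteristic zero. Composing with the Euler characteristic gives a ring homomorphism $\theta:K_0(\cD)\to\mE$. Fix a group embedding $\zeta\mapsto\hat\zeta$ of the roots of unity of $\bk$ into $\mE^\times$.

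For $\ell$ prime to $p$ and $Y\in\cD$, let $(Y^{\otimes\ell})_\zeta$ be the $\zeta$-eigenobject of the cyclic permutation of the factors. We consider the Adams operation
\[\psi_\ell(Y)\;=\;\sum_{\zeta^\ell=1}\hat\zeta\;\theta[(Y^{\otimes\ell})_\zeta]\;\in\;\mE.\]
It is additive on short exact sequences. Indeed, passing to associated graded objects reduces this to direct sums. The mixed terms in $(Y\oplus Z)^{\otimes\ell}$ are induced from proper subgroups of the cyclic group, so they contribute zero.

We write $\chi_M$ for the character of $M\in\Rep GL_m$, viewed as a function on $(\mE^\times)^m$.

\begin{lemma}\label{LemAdams}
\begin{enumerate}
\item There is $x\in(\mE^\times)^n$ such that $\psi_\ell(H(M))=\chi_M(x^\ell)$ for all $M\in\Rep G$ and all $\ell$ prime to $p$.
\item For $Y\in\cD$ there are $y_1,\ldots,y_{\bbb(Y)}\in\mE^\times$ such that $\psi_\ell(Y)=\sum_iy_i^\ell$ for all $\ell$ prime to $p$.
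\end{enumerate}
\end{lemma}
\begin{proof}
By the long exact sequence, $M\mapsto\theta[H(M)]$ is a ring homomorphism on $K_0(\Rep G)$. The latter is the ring of symmetric Laurent polynomials, so this homomorphism is evaluation at some point $x$. The functor $H$ commutes with taking the summands $(M^{\otimes\ell})_\zeta$. Counting the fixed vectors of the cyclic permutation in a basis of weight vectors gives
\[\sum_\zeta\hat\zeta\,\chi_{(M^{\otimes\ell})_\zeta}(x)\;=\;\chi_M(x^\ell).\]
This proves (1).

For (2), by additivity we can assume that $Y$ is simple, so that $\bbb(Y)=\aaa(Y)=:m$. The split Grothendieck ring of $\Tilt GL_m$ is $K_0(\Rep GL_m)$. So the same argument applies to $\Phi_Y$, and we evaluate on the natural representation.
\end{proof}

Let $M^{(r)}$ denote the pullback of $M$ along the $r$-th Frobenius endomorphism of $G$.

\begin{prop}\label{PropExact}
For large $r$, the functor $H_r:\Rep G\to\cD$, $M\mapsto H(M^{(r)})$, is exact.
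\end{prop}
\begin{proof}
The coordinates of $x$ generate a finitely generated abelian group. For large $r$, the subgroup $\Gamma$ generated by their $p^r$-th powers therefore has no element of order $p$. Take $M\in\Rep G$ and put $b=\bbb(H_r(M))$. By Lemma~\ref{LemAdams}, there are $z_j\in\Gamma$ and $y_i\in\mE^\times$ with
\[\sum_{j=1}^{\dim M}z_j^{1+pt}\;=\;\sum_{i=1}^{b}y_i^{1+pt}\qquad\mbox{for all }t\ge0.\]
Suppose that $z$ occurs exactly $e>0$ times among the $z_j$. No other value among the $z_j$ has $p$-th power $z^p$. The sequences $t\mapsto w^t$, for $w\in\mE^\times$, are linearly independent, so
\[e\;=\;\sum_{i:\;y_i^p=z^p}y_i/z.\]
The right-hand side is a sum of roots of unity, so it has at least $e$ terms. Summing over $z$ gives $b\ge\dim M$. Together with \eqref{EqUpper}, this shows that $\bbb(H_r(M))=\dim M$.

Now let $0\to M'\to M\to M''\to0$ be exact. Let $Y'$ be the kernel of $H_r(M')\to H_r(M)$ and $Y''$ the cokernel of $H_r(M)\to H_r(M'')$. Exactness in the middle gives
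\[\dim M\;=\;\dim M'+\dim M''-\bbb(Y')-\bbb(Y''),\]
so $Y'=0=Y''$.
\end{proof}

\subsection{Reduction to finite categories}

For Hopf algebras, the following is a theorem from \cite{AD}.

\begin{lemma}\label{LemFinite}
A tensor category $\cC'$ with finitely many simple objects, in which Loewy lengths are bounded, is finite.
\end{lemma}
\begin{proof}
It suffices to find a non-zero projective object. The injective hull of $\unit$ in $\Ind\cC'$ has a finite socle filtration, so it has a simple quotient $S$. Tensoring with $S^\ast$ gives an injective ind-object $J$ with an epimorphism $e:J\to\unit$. For an epimorphism $W\to\unit$ in $\cC'$, the monomorphism $J\to J\otimes W^\ast$ splits. By adjunction, $e$ then factors through $W$.

Restricting $e$ to a subobject of finite length, we find an epimorphism $y:Y\to\unit$ in $\cC'$ that factors through every epimorphism onto $\unit$. Choose such $y$ with $Y$ of minimal length. For an epimorphism $W\to Y$, we then obtain an endomorphism $t$ of $Y$ that factors through $W\to Y$ and satisfies $yt=y$. The restriction of $y$ to $\im(t)$ has the same property as $y$, so $t$ is invertible by minimality. Hence $W\to Y$ splits and $Y$ is projective.
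\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmFib}]
Fix $r$ as in Proposition~\ref{PropExact}. Applying $H_r$ to the regular representation $\bk[G]$ gives a non-zero commutative algebra $R$ in $\Ind\cD$, with $H_r(M)\otimes R\simeq R^{\dim M}$ as $R$-modules. Let $\Theta$ be as in Corollary~\ref{CorBase}(2) and set $H'=\Theta\circ H$. Then
\[H'(M^{(r)})\;\simeq\;\unit^{\dim M}\qquad\mbox{for all }M\in\Rep G.\]
Let $\cC'$ be the tensor category of subquotients of the objects $H'(M)$. It contains $\Theta(\cC)$, so by Theorem~\ref{ThmQuoted}(1) it suffices to show that $\cC'$ is finite.

The simple modules of the Frobenius kernel $G_r$ extend to $G$-modules $E_1,\ldots,E_t$, see \cite[\S II.3]{Ja}. The $G_r$-socle filtration of any $M\in\Rep G$ is $G$-stable, and its length is bounded by a number $s$ independent of $M$. Its layers are of the form $\oplus_iE_i\otimes N_i^{(r)}$. So $H'$ sends each layer to a summand of a sum of copies of $Z=\oplus_iH'(E_i)$.

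Since $H'$ is exact in the middle, $H'(M)$ has a filtration of length $s$ whose layers are subquotients of sums of copies of $Z$. Hence $\cC'$ has finitely many simple objects, and its Loewy lengths are at most $s$ times the length of $Z$. We conclude by Lemma~\ref{LemFinite}.
\end{proof}

\section{T-prime ideals}\label{SecT}

\subsection{Classification}

Below, $X$ and $X_i$ are non-zero objects of $\Ver_{p^\infty}$ over algebraically closed fields $K$ and $K_i$ that contain $\bk$.

\begin{theorem}\label{ThmWeak}
\begin{enumerate}
\item The non-zero proper weakly T-prime ideals in $\bk S_\infty$ are precisely the ideals $\TAnn(X)$.
\item We have $\TAnn(X_1)=\TAnn(X_2)$ if and only if $X_1\sim X_2$.
\item If $\bk$ is algebraically closed, then $\TAnn(X)$ is T-prime if and only if $X\simeq(X_0)_K$ for some $X_0\in\Ver_{p^\infty}(\bk)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $P$ be non-zero, proper and weakly T-prime. By \ref{skew} there is $n>0$ with $a_n\notin P$ and $a_{n+1}\in P$. Theorem~\ref{ThmEnv} applies to the category $\cA_P$ of Proposition~\ref{PropTilt}, and gives a tensor category $\cC_P$ over a field $K_P$. The image of $V$ in $\cC_P$ has annihilator ideal $P$. We extend scalars to an algebraic closure of $K_P$ by Corollary~\ref{CorBase}(1), and apply Theorem~\ref{ThmFib} to the subcategory generated by $V$. Exact SM functors between tensor categories are faithful, so this proves (1).

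For (2), assume that $\TAnn(X_1)=P=\TAnn(X_2)$. The functors $\Phi_{X_i}$ are faithful on $\cA_P$, so they extend to exact SM functors $\cC_P\to\Ver_{p^\infty}(K_i)$. These induce $\bk$-embeddings $K_P\to K_i$. Choose embeddings of $K_1$ and $K_2$ into an algebraically closed field $\Omega$ that agree on $K_P$. By Corollary~\ref{CorBase}(1), we obtain two tensor functors $(\cC_P)_\Omega\to\Ver_{p^\infty}(\Omega)$, which send $V$ to $(X_1)_\Omega$ and $(X_2)_\Omega$. They are isomorphic by Theorem~\ref{ThmQuoted}(2), so $X_1\sim X_2$. The converse is clear.

One direction of (3) is \cite[Proposition~2.4.3]{Co4}. Assume that $P=\TAnn(X)$ is T-prime. Then $K_P=\bk$, by Proposition~\ref{PropTilt}(1) and Theorem~\ref{ThmEnv}(2). By the proof of (2), \emph{any} two $\bk$-embeddings of $K$ into an algebraically closed field then turn $X$ into isomorphic objects.

We view $X$ as a $K$-point of the $\bk$-variety of modules of a fixed dimension over a finite dimensional algebra. Let $Z$ be the closure of this point. Apply the above to the two embeddings of $K$ into an algebraic closure of the fraction field of $K\otimes_{\bk}K$. It follows that the generic point of $Z\times Z$ lies in the constructible set of pairs of isomorphic modules. This set thus contains a dense open subset $O$ of $Z\times Z$. For a $\bk$-point $(X_0',X_0)$ of $O$, the generic point of $Z\times\{X_0\}$ lies in $O$. Hence $X\simeq(X_0)_K$.
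\end{proof}

\begin{proof}[Proof of Theorem~B]
The map $\TAnn_{\cC}$ is a semiring homomorphism by \cite[Proposition~2.4.3]{Co4}, and only $0$ is sent to $\bk S_\infty$. For $\cC=\Ver_{p^\infty}$, it is surjective by Theorem~\ref{ThmWeak}(1) and (3). It is injective by Theorem~\ref{ThmWeak}(2), since finite dimensional modules that become isomorphic over an extension field are isomorphic.

Conversely, assume that $\TAnn_{\cC}$ is bijective. For $m\ge2$, take $U\in\cC$ with the same annihilator ideal as the image in $\Ver_{p^m}$ of the natural $SL_2$-module. Then $\aaa(U)=2$. By \ref{pairing}, the object $\Lambda^2U$ has the same annihilator ideal as $\unit$, so $\Lambda^2U\simeq\unit$. Hence $\Phi_U$ descends to an SM functor $\Tilt SL_2\to\cC$.

Every non-zero tensor ideal in $\Tilt SL_2$ is generated by a Steinberg module, see \cite{Co1}. The Steinberg modules are images of elements of $\bk S_d$ acting on powers of the natural module. So the kernel of our functor is determined by $\TAnn(U)$, and is generated by the $m$-th Steinberg module. We obtain a tensor functor $s_m:\Ver_{p^m}\to\cC$, which is an equivalence onto a tensor subcategory.

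An object $Y$ lies in this subcategory if and only if $\TAnn(Y)$ comes from $\Ver_{p^m}$. So these subcategories form a chain with union $\cC$. By Theorem~\ref{ThmQuoted}(2), the restriction of $s_{m+1}$ to $\Ver_{p^m}$ is isomorphic to $s_m$. The $s_m$ thus glue to an equivalence $\Ver_{p^\infty}\to\cC$.
\end{proof}

\subsection{Families}

\begin{example}
Let $\bk$ be algebraically closed. For $m\ge3$, the image in $\Ver_{p^m}$ of the tilting module of highest weight $2p-2$ is indecomposable. Its composition factors are $\unit$, $\unit$ and a self-dual simple object $E_m\not\simeq\unit$, see \cite[\S4]{BEO}. So $\Ext^1(\unit,E_m)\neq0$. The $E_m$ are pairwise non-isomorphic, as their Frobenius--Perron dimensions differ. Fix a non-zero class in each $\Ext^1(\unit,E_m)$. Four distinct lines in $K^2$, with cross-ratio $t$, then define an extension
\[0\to E_3\oplus E_4\oplus E_5\oplus E_6\to X_t\to K^2\otimes\unit\to0,\]
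in which the $i$-th line is the kernel of the $i$-th component of the extension class. The object $X_t$ determines $t$. For $t\in\bk$ we obtain pairwise distinct T-prime ideals $\TAnn(X_t)$. For $t$ transcendental over $\bk$, the ideal $\TAnn(X_t)$ is weakly T-prime but not T-prime.
\end{example}

\section{The ideals $I(X,\lambda)$}\label{SecMod}

Fix an algebraically closed field $K\supset\bk$ and a non-zero object $X$ in $\cD=\Ver_{p^\infty}(K)$. Set $n=\aaa(X)$ and $L=\Lambda^nX$. For $X=\unit$ the modules below are FI-modules, and our use of shifts is modelled on \cite{Na, SS}.

\subsection{Modules over the tensor algebra}

\subsubsection{} An {\bf $X$-module} $M$ is a functor from finite sets and bijections to $\cD$, with natural, associative and unital multiplication morphisms
\[M(S)\otimes X^{\otimes T}\;\to\;M(S\sqcup T).\]
These modules form an abelian category. For $Y\in\cD$ and a finite set $B$, we have the module $M\otimes Y$ and the shift $\Sigma^BM:S\mapsto M(S\sqcup B)$.

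An object $E\in\cD$ with an action of $S_r$ defines an object $E(R)$ for each set $R$ of size $r$. The {\bf free module of level $r$} on $E$ is
\[\sF(E)(S)\;=\;\bigoplus_{R\subset S,\;|R|=r}E(R)\otimes X^{\otimes(S\setminus R)}.\]
So $\sF(E)([d])$ is induced from $E\boxtimes X^{\otimes(d-r)}$. The functor $\sF$ is exact. Sorting the summands according to $R\cap B$ gives
\begin{equation}\label{EqShift}
\Sigma^B\sF(E)\;=\;\left(\sF(E)\otimes X^{\otimes B}\right)\,\oplus\,F',
\end{equation}
where $F'$ is a finite sum of free modules of level less than $r$. A module has {\bf level at most $r$} if it is a subquotient of a finite sum of free modules of level at most $r$.

\subsubsection{} The {\bf torsion} submodule of $M$ consists of the largest subobjects of the $M(S)$ that are killed by multiplication with $L^{\otimes m}\subset X^{\otimes nm}$ for large $m$. Let $\overline M$ be the quotient of $M$ by its torsion. Since $L$ is invertible, the morphisms
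\[\overline M([d])\otimes L^{\otimes m}\;\to\;\overline M([d+nm])\]
are monomorphisms. Hence an element $f\in\bk S_e$ kills $\overline M([d])$ for all large $d$ if and only if it does so for all $d\ge e$. The elements with this property form an ideal $\Ann(M)<\bk S_\infty$. Free modules have no torsion, so
\[I(X,\lambda)\;=\;\Ann\sF(D^\lambda).\]

The ideal $\Ann(M)$ does not change if we shift $M$, tensor it with a non-zero object, or divide it by a torsion submodule. For a submodule $M'\subset M$ we have
\begin{equation}\label{EqAnn}
\Ann(M')\Ann(M/M')\;\subset\;\Ann(M)\;\subset\;\Ann(M')\cap\Ann(M/M').
\end{equation}
For the first inclusion, note that if $f\in\Ann(M/M')_d$, then the product of $fM([d])$ with $L^{\otimes m}$ lies in $M'$ for large $m$.

The simple objects with an action of $S_r$ in $\cD$ are the $D^\lambda\otimes Y$ with $Y\in\cD$ simple.

\begin{lemma}\label{LemKey}
Let $E=D^\lambda\otimes Y$ with $Y$ simple, and let $M$ be a non-zero submodule of $F=\sF(E)$. There is $m\ge0$ such that, for $B=[nm]$, the projection of $\Sigma^BM$ to the summand $F\otimes X^{\otimes B}$ in \eqref{EqShift} contains $F\otimes L^{\otimes m}$.
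\end{lemma}
\begin{proof}
Put $r=|\lambda|$. For a finite set $B$, let $N(B)\subset E\otimes X^{\otimes B}$ be the projection of $M([r]\sqcup B)$ to the summand with $R=[r]$. It is stable under $S_r$ and under the permutations of $B$, and $N(B)\otimes X^{\otimes T}\subset N(B\sqcup T)$. Since $M\neq0$, we have $N([m])\neq0$ for some $m$.

We multiply $N([m])$ with $(\Lambda^{n-1}X)^{\otimes m}$, match each of the $m$ copies of $X$ with one copy of $\Lambda^{n-1}X$, and apply the element $c$ from \ref{pairing} to each pair. The result is a subobject of $N([nm])$ that is contained in $E\otimes L^{\otimes m}$. It is $S_r$-stable, and it is non-zero because the pairing is perfect. By simplicity, it equals $E\otimes L^{\otimes m}$. The conclusion follows, since $E\otimes L^{\otimes m}$ generates $F\otimes L^{\otimes m}$.
\end{proof}

\subsection{Prime annihilators}

\begin{prop}\label{PropPrime}
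Every non-zero submodule $M$ of $\sF(D^\lambda\otimes Y)$, with $Y$ simple, has $\Ann(M)=I(X,\lambda)$. The ideal $I(X,\lambda)$ is prime.
\end{prop}
\begin{proof}
Write $F=\sF(D^\lambda\otimes Y)$. By Lemma~\ref{LemKey}, the module $F\otimes L^{\otimes m}$ is a subquotient of $\Sigma^BM$. So $\Ann(M)\subset\Ann(F)\subset\Ann(M)$, by \eqref{EqAnn}.

Let $J,J'$ be ideals with $J'J\subset I(X,\lambda)$ and $J\not\subset I(X,\lambda)$. The objects $J_dF([d])$ form a non-zero submodule $M$ of $F$, and $J'\subset\Ann(M)=I(X,\lambda)$.
\end{proof}

\begin{prop}\label{PropLevel}
Let $M$ be an $X$-module of level at most $r$. If $\Ann(M)$ is prime, then it equals $I(X,\lambda)$ for some $p$-regular $\lambda$ with $|\lambda|\le r$.
\end{prop}
\begin{proof}
We use induction on $r$. Only the zero module has level at most $-1$, and its annihilator is not prime. By \eqref{EqAnn} and primeness, for any finite filtration of $M$ one of the layers has annihilator $\Ann(M)$. Using composition series of the generating objects of the free modules, we may thus assume that $M=M_1/M_2$ with
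\[M_2\;\subset\;M_1\;\subset\;F=\sF(D^\lambda\otimes Y),\]
where $Y$ is simple and $|\lambda|=r$. If $M_2=0$, we are done by Proposition~\ref{PropPrime}.

Otherwise we apply Lemma~\ref{LemKey} to $M_2$. In the notation of \eqref{EqShift}, it gives
\[F\otimes L^{\otimes m}\;\subset\;\Sigma^BM_2+F'.\]
So the image of the multiplication morphism
\[M\otimes L^{\otimes m}\;\to\;\Sigma^BM\;\subset\;\Sigma^BF/\Sigma^BM_2\]
is contained in the image of $F'$, and has level at most $r-1$. The kernel of this morphism is torsion, so its image has annihilator $\Ann(M)$. The induction hypothesis applies.
\end{proof}

\subsubsection{} For an ideal $I<\bk S_\infty$ we set
\[\sqrt[\bullet]{I}\;=\;\{g\in\bk S_\infty\mid g^{\bullet j}\in I\mbox{ for some }j>0\}.\]
For $\tau\in S_r$, let $\tilde\tau\in S_{r(n+1)}$ be the corresponding permutation of $r$ consecutive blocks of size $n+1$, preserving the order within blocks. We extend $\tau\mapsto\tilde\tau$ linearly.

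\begin{lemma}\label{LemRecover}
Set $I=I(X,\lambda)$ and $r=|\lambda|$.
\begin{enumerate}
\item We have $\sqrt[\bullet]{I}=\TAnn(X)$.
\item The number $r$ is the largest $j$ with $a_{n+1}^{\bullet j}\notin I$.
\item For $\tau\in\bk S_r$, we have $\tilde\tau\,a_{n+1}^{\bullet r}\in I$ if and only if $\tau D^\lambda=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $F=\sF(D^\lambda)$. A set $R$ of size $r$ misses at least one of $r+1$ disjoint blocks. So $g^{\bullet(r+1)}\in I$ for every $g\in\TAnn(X)$. On the other hand, the summands of $F([d])$ with $R\cap[e]=\varnothing$ show that $I_e\subset\TAnn(X)$. As $\TAnn(X)$ is weakly T-prime, (1) follows. We also find that $a_{n+1}^{\bullet(r+1)}\in I$.

The element $a_{n+1}^{\bullet r}$ kills every summand of $F([d])$, except those for which $R$ meets each of the $r$ blocks exactly once. Let $R_0$ be the set of the last elements of the blocks. The remaining summands form a module induced from the summand for $R_0$, along $S_n^{\times r}<S_{n+1}^{\times r}$. Projection to that summand therefore identifies the image of $a_{n+1}^{\bullet r}$ with
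\[D^\lambda\otimes L^{\otimes r}\otimes X^{\otimes(d-r(n+1))}.\]
This projection commutes with the permutations $\tilde\tau$, which act trivially on $L^{\otimes r}$ by \ref{pairing}. This proves (3). The case $\tau=1$ completes the proof of (2).
\end{proof}

\section{Classification of prime ideals}\label{SecClass}

Fix a non-zero prime ideal $I<\bk S_\infty$ and set $P=\sqrt[\bullet]{I}$.

\subsection{The radical of a prime ideal}

\begin{lemma}\label{LemRad}
The set $P$ is a non-zero proper weakly T-prime ideal. If $f\bullet u\in I$ and $u\notin P$, then $f\in I$.
\end{lemma}
\begin{proof}
Take $f\in\bk S_d\setminus I$ and $u\notin P$. Then $u^{\bullet(d+1)}\notin I$. By primeness, there is $\sigma\in S_\infty$ with
\[\sigma^{-1}f\sigma\cdot u^{\bullet(d+1)}\;\notin\;I.\]
The first factor involves only $d$ points, so it misses one of the $d+1$ blocks. The displayed element is thus a multiple of a conjugate of $f\bullet u$, and $f\bullet u\notin I$.

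The set $P$ is stable under multiplication by $\bk S_\infty$ on both sides, since $(zgz')^{\bullet j}=z^{\bullet j}g^{\bullet j}z'^{\bullet j}$. Expanding $(g+g')^{\bullet2j}$ shows that it is closed under addition. We have $I\subset P$ and $1\notin P$. Finally, if $u,v\notin P$, then the first paragraph shows that $u^{\bullet j}\bullet v^{\bullet j}\notin I$ for all $j$. So $u\bullet v\notin P$.
\end{proof}

\subsubsection{} By Theorem~\ref{ThmWeak}(1), we have $P=\TAnn(X)$ for some $X\neq0$ in $\Ver_{p^\infty}(K)$. Set $n=\aaa(X)$, so that $a_n\notin P$ and $a_{n+1}\in P$. Since a $\bullet$-power of $a_{n+1}$ lies in $I$, we can choose $h>0$ and $w\in\bk S_h\setminus I$ with $w\bullet a_{n+1}\in I$. We always form $w\bullet g$ with $w$ regarded in $\bk S_h$. Consider the ideal
\[Q\;=\;\{g\in\bk S_\infty\mid w\bullet g\in I\}.\]
It contains $I$ and $a_{n+1}$. By Lemma~\ref{LemRad}, if $g\bullet u\in Q$ and $u\notin P$, then $g\in Q$.

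\begin{lemma}\label{LemNil}
Every finitely generated ideal $P_0\subset P$ satisfies $P_0^N\subset Q$ for some $N$.
\end{lemma}
\begin{proof}
We first claim that, for $g,g'\in\bk S_d$,
\[(gg')\bullet a_n^{\bullet d}\;\in\;(g\bullet g')+(a_{n+1}).\]
The left-hand side equals $g\,(1_d\bullet a_n^{\bullet d})\,g'$. Match the $d$ blocks of size $n$ with the points $i\in[d]$. Modulo $(a_{n+1})$, the skew symmetriser on the $i$-th block is a linear combination of permutations of that block and $i$ which move $i$. So the left-hand side is congruent to a linear combination of elements $g\rho g'$ with $\rho([d])\cap[d]=\varnothing$. Each of these is a conjugate of $g\bullet g'$ multiplied by $\rho$, which proves the claim.

By induction, for $g_1,\ldots,g_N\in\bk S_d$,
\[(g_1\cdots g_N)\bullet a_n^{\bullet d(N-1)}\;\in\;(g_1\bullet\cdots\bullet g_N)+(a_{n+1}).\]
Suppose that $P_0$ has $s$ generators, whose $j$-th $\bullet$-powers lie in $I$, and take $N=sj$. Any $\bullet$-product of $N$ generators contains $j$ equal factors. So $g_1\bullet\cdots\bullet g_N\in I$ whenever all $g_i$ are in $P_0$. The right-hand side then lies in $Q$, and $a_n\notin P$ implies that $g_1\cdots g_N\in Q$.
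\end{proof}

\subsection{A module with prescribed annihilator}

\subsubsection{} Let $F=\sF(KS_h)$ be the free $X$-module on the regular representation. For $d\ge h$ we have
\[F([d])\;=\;KS_d\otimes_{KS_{d-h}}X^{\otimes(d-h)},\]
where $S_{d-h}$ permutes $\{h+1,\ldots,d\}$. Each $z\in\bk S_d$ gives a morphism $z_\ast=z\otimes-$ from $X^{\otimes(d-h)}$ to $F([d])$. Define
\[\fr_d=\{z\in\bk S_d\mid zw\in I\}\qquad\mbox{and}\qquad N([d])=\sum_{z\in\fr_d}\im(z_\ast).\]
The $\fr_d$ form an increasing chain of left ideals, so $N$ is a submodule of $F$. We put $M=F/N$.

\subsubsection{} For an ideal $\fb<\bk S_\infty$, consider the left ideals
\[W(\fb)=I+\bk S_\infty\cdot(w\bullet\fb)\quad\mbox{and}\quad\overline W(\fb)=\{y\mid y\bullet u\in W(\fb)\mbox{ for some }u\notin P\}.\]
Here $y\bullet u$ is formed by regarding $y$ in some $\bk S_d$ with $d\ge h$. The left ideal $W(\fb)$ is stable under right multiplication by permutations that fix $[h]$ pointwise. So the choice of $d$ is irrelevant, and $\overline W(\fb)$ has the same stability property. Since the complement of $P$ is closed under $\bullet$, the set $\overline W(\fb)$ is indeed a left ideal, and $y\bullet u\in\overline W(\fb)$ with $u\notin P$ implies $y\in\overline W(\fb)$. By Lemma~\ref{LemRad}, we have $\overline W(Q)=I$.

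\begin{lemma}\label{LemLift}
If $z\in\bk S_d$, with $d\ge h$, satisfies $\im(z_\ast)\subset N([d])$, then $zw\in\overline W(P)$.
\end{lemma}
\begin{proof}
Let $\cA$ be the SM subcategory of $\Ver_{p^\infty}(K)$ whose objects are finite sums of tensor powers of $X$, and whose morphisms are matrices over the algebras $\bk S_e/P_e$. Choose representatives $\sigma_\alpha$ of $S_d/S_{d-h}$. They identify $F([d])$ with a sum of copies of $Y=X^{\otimes(d-h)}$. If $z=\sum_\alpha\sigma_\alpha(1_h\bullet z_\alpha)$, then $z_\ast$ is the column vector $(z_\alpha)$, which is a morphism in $\cA$.

A basis $z_1,\ldots,z_t$ of $\fr_d$ similarly gives a morphism $\rho:Y^t\to F([d])$ in $\cA$, with entries $z_{i,\alpha}$ and image $N([d])$. Let $s\ge0$ be maximal with $a_s\circ\rho^{\otimes s}\neq0$. Then $a_{s+1}$ kills $N([d])^{\otimes(s+1)}$, so $a_{s+1}\circ(\rho^{\otimes s}\otimes z_\ast)=0$.

We apply Lemma~\ref{LemCramer} in $\cA$, and select a matrix entry $u\notin P$ of $a_s\circ\rho^{\otimes s}$. It follows that $z_\ast\otimes u$ factors in $\cA$ through $\rho\otimes\id$. In other words, there are $\psi_i\in\bk S_\infty$ with
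\[z_\alpha\bullet u\;\equiv\;\sum_iz_{i,\alpha}\psi_i\pmod P\qquad\mbox{for all }\alpha.\]
Applying $\sigma_\alpha(1_h\bullet-)$ and summing over $\alpha$ gives
\[z\bullet u\;\in\;\sum_iz_i\,(1_h\bullet\psi_i)+\bk S_\infty\cdot(1_h\bullet P).\]
We multiply on the right by $w$, which commutes with $1_h\bullet\bk S_\infty$. Since $z_iw\in I$, we obtain $(zw)\bullet u\in W(P)$.
\end{proof}

\begin{prop}\label{PropAnn}
We have $\Ann(M)=I$.
\end{prop}
\begin{proof}
For $f\in I_d$ and $\sigma\in S_d$ we have $f\sigma\in\fr_d$. Hence $I\subset\Ann(M)$.

Conversely, take $f\in\Ann(M)_e$ and $\sigma\in S_{e+h}$. The image of $(f\sigma)_\ast$ in $M([e+h])$ is torsion. So for large $m$, the element $(f\sigma)\bullet a_n^{\bullet m}$ satisfies the hypothesis of Lemma~\ref{LemLift}. As $a_n\notin P$, we find $f\sigma w\in\overline W(P)$. There are finitely many $\sigma$, so there is a finitely generated ideal $P_0\subset P$ with $f\sigma w\in\overline W(P_0)$ for all of them.

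Every element of $S_\infty$ has the form $\tau\sigma\tau'$, where $\sigma\in S_{e+h}$, while $\tau$ fixes $[e]$ pointwise and $\tau'$ fixes $[h]$ pointwise. Then $f\tau\sigma\tau'w=\tau(f\sigma w)\tau'$. Therefore
\[(f)\,w\;\subset\;\overline W(P_0).\]
For an ideal $\fb$ and $g\in\fb$, multiplying on the right by $1_h\bullet g$ gives $(f)\,(w\bullet g)\subset\overline W(P_0\fb)$. So $(f)\,W(\fb)\subset\overline W(P_0\fb)$, and consequently
\[(f)\,\overline W(\fb)\;\subset\;\overline W(P_0\fb).\]
With $N$ as in Lemma~\ref{LemNil}, we conclude that
\[(f)^N\,w\;\subset\;\overline W(P_0^N)\;\subset\;\overline W(Q)\;=\;I.\]
Since $I$ is prime and $w\notin I$, it follows that $f\in I$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~A]
The ideals $I(X,\lambda)$ are prime by Proposition~\ref{PropPrime}, and non-zero by Lemma~\ref{LemRecover}(2). By Proposition~\ref{PropAnn}, every non-zero prime ideal is the annihilator of an $X$-module of level at most $h$, for some $X$ and $h$. By Proposition~\ref{PropLevel}, it is therefore of the form $I(X,\lambda)$.

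Suppose that $I(X,\lambda)=I(Y,\mu)$. By Lemma~\ref{LemRecover}(1) we have $\TAnn(X)=\TAnn(Y)$. So $\aaa(X)=\aaa(Y)$, and $X\sim Y$ by Theorem~\ref{ThmWeak}(2). By Lemma~\ref{LemRecover}(2) and (3), we have $|\lambda|=|\mu|$, and $D^\lambda$ and $D^\mu$ have the same annihilator. So $\lambda=\mu$. Conversely, $I(X,\lambda)$ is unchanged by extension of scalars, so it only depends on $\lambda$ and the $\sim$-class of $X$.
\end{proof}

\begin{corollary}
If $X$ is not semisimple, then the prime ideal $I(X,\lambda)$ is not semiprimitive.
\end{corollary}
\begin{proof}
Let $\gr X$ be the direct sum of the composition factors of $X$. By \eqref{EqShift}, the ideal $I(X,\lambda)_e$ is the annihilator of the sum of the modules $\sF(\Res_{S_j}D^\lambda)([e])$, with $j\le|\lambda|$. These have finite $S_e$-stable filtrations, whose associated graded objects are the corresponding modules for $\gr X$. So $I(X,\lambda)\subset I(\gr X,\lambda)$, and the quotient is locally nilpotent. The quotient is non-zero by Theorem~A, and it lies in the Jacobson radical of $\bk S_\infty/I(X,\lambda)$.
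\end{proof}

\end{document}
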